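\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gk}{generalized K\"ahler}

\begin{document}

\title{Fundamental groups in generalized K\"ahler geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

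\begin{abstract}
We construct compact aspherical generalized K\"ahler manifolds which retract onto closed hyperbolic manifolds of dimensions 3 and 7, and onto compact quotients of $\SL_n(\C)/\SU(n)$ for every $n$. We deduce that every finitely presented group is a quotient of the fundamental group of a compact generalized K\"ahler 16-manifold, by a homomorphism which is injective on second cohomology for all rational coefficient modules. As a consequence, the classical restrictions that formality, harmonic maps and nonabelian Hodge theory place on K\"ahler groups fail for generalized K\"ahler manifolds, and hence for pluriclosed ones.
\end{abstract}

\section*{Introduction}

Generalized K\"ahler structures first appeared as the target geometry of $(2,2)$ sigma models \cite{GHR84} and were given their present form by Gualtieri \cite{Gu14}. Compact examples which carry no K\"ahler metric are scarce. They include even dimensional compact semisimple Lie groups \cite{Gu14}, certain surfaces of class VII \cite{AG07}, certain solvmanifolds \cite{FT09,FP21,SW25} and bundles with K\"ahler fibre over Inoue surfaces \cite{BF23}.

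A basic question is how much of the topology of K\"ahler manifolds persists in this setting. Cavalcanti \cite{Ca07} took it up for formality. He showed that the algebra of forms of an associated Lie algebroid is formal when the corresponding canonical bundle is holomorphically trivial, and used this to rule out invariant structures on nilmanifolds other than tori. Brienza and Fino \cite{BF23} later studied the formality of their examples, and observed that little had been learnt in general.

Many of the strongest restrictions on K\"ahler manifolds concern the fundamental group \cite{ABCKT}. The simplest, that $b_1$ is even, already fails for the Hopf surface, which is \gk. There are deeper ones. If $X$ is a compact K\"ahler manifold, then:
\begin{enumerate}
\item[(K1)] all triple Massey products of classes in $H^1(X;\R)$ vanish \cite{DGMS75};
\item[(K2)] for an infinite cyclic cover $\hat X$, the deck transformation $t$ acts semisimply on the $\Q[t^{\pm1}]$-torsion of $H_1(\hat X;\Q)$ \cite{BLW18};
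\item[(K3)] every map from $X$ to a closed real hyperbolic manifold is zero on rational homology in degrees greater than two \cite{Sa86,CT89};
\item[(K4)] a locally rigid irreducible representation $\pi_1(X)\to\SL_n(\C)$ comes from a complex variation of Hodge structure, and so preserves a nondegenerate Hermitian form \cite{Si92}.
\end{enumerate}
There were reasons to expect some of these to survive. The K\"ahler identities have a \gk\ version \cite{Gu04}. Also, Jost and Yau \cite{JY93} extended the harmonic map method behind (K3) to Hermitian $m$-folds with $dd^c\omega^{m-2}=0$, and these include all \gk\ manifolds of real dimension at most six.

We show that none of the four survives. For every $n$ we construct compact aspherical \gk\ manifolds of real dimension $4n^2$ which \emph{retract onto compact quotients of $\SL_n(\C)/\SU(n)$} (Theorem \ref{matrices}). For $n=2$ these quotients are hyperbolic 3-manifolds. A further family, of dimension 32, retracts onto closed hyperbolic 7-manifolds (Theorem \ref{octonions}).

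The family with $n=2$ has a universal property. Every closed oriented 3-manifold is dominated by one of its members (Theorem \ref{three manifolds}). Moreover, \emph{for every finitely presented group $G$ there are a member $M$ of the family and a surjection $\pi_1(M)\to G$ such that $H^2(G;\V)\to H^2(M;\V)$ is injective for every $\Q G$-module $\V$} (Theorem \ref{groups}). So every obstruction which lives in the second cohomology of some finitely presented group, with coefficients of characteristic zero, also occurs on a compact \gk\ 16-manifold. As far as we know, these results are new even for the larger class of pluriclosed (or SKT) manifolds.

The model for the construction is the Inoue surface \cite{In74}, a quotient of $\mathbb H\times\C$ built from a cubic number field. Apostolov and Gualtieri \cite{AG07} observed that the metric $y^{-2}|dz|^2+y|dw|^2$, with $y=\mathrm{Im}\,z$, makes it \gk. Its generalizations in \cite{OT05,EP19} have solvable fundamental group. We replace $z$ and $w$ by $n\times n$ matrices and $y|dw|^2$ by $\tr(dw^*\,y\,dw)$. The metric is still \gk, because it is linear in $y$ along the second factor, and it acquires an isometric action of $\SL_n(\C)$. The key observation is that the cubic form $\tr(w^*yw)$ is a real form of $\tr(abc)$, whose cyclic symmetry can be matched with the Galois action on a cubic field. This provides a lattice of translations which is preserved by a cocompact subgroup of $\SL_n(\C)$. For octonions the same symmetry is triality. The passage to arbitrary groups uses two theorems about 3-manifolds, due to Liu and Sun \cite{LS18} and to Panov and Petrunin \cite{PP12}.

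We do not realize $G$ itself as a fundamental group, since our surjections have large kernel. We also note that the 3-form $H$ is never exact in our examples.

\section{Dominant maps}

This section isolates a property of maps under which obstructions pull back to obstructions. The principle that Massey products and nonformality are inherited under domination of manifolds is due to Taylor and to Milivojevi\'c, Stelzig and Zoller; see \cite{MSZ23}. We need an elementary version for groups. Spaces are connected CW complexes, and local systems are local systems of rational vector spaces of any dimension.

\begin{definition}
A map $f:X\to Y$ is {\it dominant} if it is surjective on fundamental groups and $f^*:H^\bullet(Y;\V)\to H^\bullet(X;f^*\V)$ is injective for every local system $\V$ on $Y$. A homomorphism $\phi:\pi\to G$ is {\it 2-dominant} if it is surjective and $\phi^*:H^2(G;\V)\to H^2(\pi;\V)$ is injective for every $\Q G$-module $\V$.
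\end{definition}

Both properties are preserved by composition.

\begin{lemma}\label{dominant}
The following maps are dominant:
\begin{enumerate}
\item a map which has a section;
\item a map of degree one between closed oriented manifolds;
\item the quotient map of a simplicial involution with at least one fixed point.
\end{enumerate}
A dominant map induces a 2-dominant homomorphism of fundamental groups.
\end{lemma}

\begin{proof}
The first case is clear. A map $f:X\to Y$ of degree one does not lift to a nontrivial connected cover of $Y$, so it is surjective on $\pi_1$. If $f^*\alpha=0$, then $\alpha\cap[Y]=f_*(f^*\alpha\cap[X])=0$, and $\alpha=0$ by Poincar\'e duality with local coefficients.

In the third case, subdivide $X$ so that the quotient $Y$ is a simplicial complex whose simplices are the orbits of simplices of $X$, and so that invariant simplices are fixed pointwise. Then $C^\bullet(Y;\V)$ is the invariant part of $C^\bullet(X;f^*\V)$, and averaging over the involution is a left inverse of $f^*$. An edge loop in $Y$ based at the image of a fixed vertex lifts to an edge path in $X$. The lift is closed, as the base point has only one preimage. So $f$ is surjective on $\pi_1$.

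Finally, $H^2(\pi_1Y;\V)\to H^2(Y;\V)$ is always injective, because a classifying space for $\pi_1Y$ is obtained by attaching cells of dimension at least three to $Y$. If $f$ is dominant, the composite $H^2(\pi_1Y;\V)\to H^2(X;f^*\V)$ is therefore injective, and it factors through $H^2(\pi_1X;\V)$.
\end{proof}

\begin{lemma}\label{lifting}
Let $\phi:\pi\to G$ be 2-dominant and let $\tilde Q\to Q$ be a surjection of groups whose kernel is a rational vector space. A homomorphism $\rho:G\to Q$ lifts to $\tilde Q$ if and only if $\rho\circ\phi$ does.
\end{lemma}

\begin{proof}
Conjugation makes the kernel $\V$ into a $\Q Q$-module, and the extension has a class $e\in H^2(Q;\V)$. The two lifts exist exactly when $\rho^*e$ and $\phi^*\rho^*e$, respectively, vanish.
\end{proof}

Given a surjection $\chi:G\to\Z$, the {\it Alexander module} $A(G,\chi)=H_1(\ker\chi;\Q)$ is a module over $\Q[t^{\pm1}]$. It is the first homology of the corresponding infinite cyclic cover of any space with fundamental group $G$. We call a Massey product {\it nonzero} if it is defined and does not contain zero.

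\begin{lemma}\label{inherit}
Let $\phi:\pi\to G$ be 2-dominant.
\begin{enumerate}
\item If $a_1,a_2,a_3\in H^1(G;\R)$ have nonzero Massey product, then so do their pullbacks to $\pi$.
\item For every surjection $\chi:G\to\Z$, the module $A(G,\chi)$ is a direct summand of $A(\pi,\chi\circ\phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_4$ be the group of real upper unitriangular $4\times4$ matrices, and let $U_4\to\R^3$ record the entries just above the diagonal. Its kernel is the vector group $\R^3$. By Dwyer's criterion \cite{Dw75}, $\langle a_1,a_2,a_3\rangle$ is defined and contains zero if and only if $(a_1,a_2,a_3):G\to\R^3$ lifts to $U_4$. The pullback of a defined product is defined, so the first claim follows from Lemma \ref{lifting}.

For the second, put $A=A(G,\chi)$ and $B=A(\pi,\chi\circ\phi)$, so that $\phi$ induces a surjection $B\to A$. Choose $s\in\pi$ with $\chi(\phi(s))=1$. The elements $s$ and $\phi(s)$ split $\pi$ and $G$ as semidirect products, and give homomorphisms $\pi\to B\rtimes\Z$ and $\rho:G\to A\rtimes\Z$. The first is a lift of $\rho\circ\phi$. By Lemma \ref{lifting}, $\rho$ itself lifts to $B\rtimes\Z$. The restriction of this lift to $\ker\chi$ induces a $\Q[t^{\pm1}]$-linear section $A\to B$.
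\end{proof}

\begin{example}\label{heisenberg}
The integer Heisenberg group is the fundamental group of a 3-dimensional nilmanifold with invariant coframe satisfying $de^1=de^2=0$ and $de^3=e^1\wedge e^2$. All cup products of classes of degree one vanish, so $\langle [e^1],[e^1],[e^2]\rangle$ has no indeterminacy. It equals $\pm[e^1\wedge e^3]\neq0$.
\end{example}

\begin{example}\label{modules}
Every finitely generated $\Q[t^{\pm1}]$-module is an Alexander module of a finitely presented group. Indeed, it has the form $\bigoplus_{j=1}^r\Q[t^{\pm1}]/(p_j)$, with $p_j=\sum_kc_{jk}t^k\in\Z[t]$ possibly zero, and we can take
$$G=\Big\langle t,a_1,\dots,a_r\ \Big|\ \prod_k t^ka_j^{c_{jk}}t^{-k}=1,\ 1\le j\le r\Big\rangle,$$
with $\chi(t)=1$ and $\chi(a_j)=0$.
\end{example}

\section{Generalized K\"ahler structures and convex cones}

This section describes the local geometry of our examples. By a theorem of Gualtieri \cite{Gu14}, the usual definition by two commuting generalized complex structures is equivalent, up to the action of 2-forms, to the following one. We write $d^c=i(\overline\partial-\partial)$.

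\begin{definition}
A {\it \gk\ structure} consists of a Riemannian metric $g$ and two integrable orthogonal complex structures $I_\pm$, whose Hermitian forms $\omega_\pm=g(I_\pm\cdot,\cdot)$ satisfy
\begin{equation}\label{gk}
d^c_+\omega_+=-d^c_-\omega_-=H,\qquad dH=0.
\end{equation}
\end{definition}

In particular $dd^c_+\omega_+=0$, that is, $(g,I_+)$ is pluriclosed.

\begin{definition}
A {\it cone datum} $(V,C,W,h)$ consists of a real vector space $V$, a nonempty open convex cone $C\subset V$ containing no line, a nonzero complex vector space $W$, and a linear map $y\mapsto h_y$ from $V$ to the Hermitian forms on $W$ such that $h_y$ is positive definite for $y\in C$. Both spaces are finite dimensional. An {\it automorphism} of the datum is a pair $(a,b)\in\GL(V)\times\GL_\C(W)$ with
$$aC=C\qquad\mbox{and}\qquad h_{ay}(bw,bw')=h_y(w,w').$$
\end{definition}

Let $T=V+iC\subset V\otimes\C$ be the tube domain over $C$, with points $z=x+iy$. We recall its Koszul--Vinberg metric \cite{Vi63}. The dual cone $C^*$ has nonempty interior, and
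$$\varphi(y)=\int_{C^*}e^{-\xi(y)}\,d\xi$$
is a smooth positive function on $C$. The Hessian of $\log\varphi$ at $y$ is the covariance of the probability measure $\varphi(y)^{-1}e^{-\xi(y)}d\xi$ on $C^*$, so it is positive definite. If $aC=C$, then $\varphi(ay)=|\det a|^{-1}\varphi(y)$. Therefore
$$\omega_T=i\partial\overline\partial\log\varphi(y)$$
is the form of a K\"ahler metric $g_T$ on $T$, which is invariant under translations by $V$ and under linear automorphisms of $C$.

\begin{proposition}\label{local}
For any cone datum, the metric and complex structures
$$g=g_T+\mathrm{Re}\,h_y(dw,dw),\qquad I_\pm=(I_T,\pm I_W)$$
form a \gk\ structure on $T\times W$. It is invariant under translations by $V\oplus W$ and under the maps $(z,w)\mapsto(az,bw)$, where $(a,b)$ is an automorphism of the datum.
\end{proposition}

\begin{proof}
The structures $I_\pm$ are integrable and orthogonal, and the invariance follows from the definitions. Choose linear coordinates on $V$ and write $h_y=\sum y^jh_j$. Let $\eta_j=\mathrm{Re}\,h_j(I_W\cdot,\cdot)$, a constant real 2-form on $W$. Then
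$$\omega_\pm=\omega_T\pm\sum_jy^j\eta_j.$$
The forms $\omega_T$ and $\eta_j$ are closed and of type $(1,1)$ for both complex structures, so they are annihilated by $d^c_\pm$. The functions $z^j=x^j+iy^j$ are holomorphic for both, so $d^c_\pm y^j=-dx^j$. Hence
\begin{equation}\label{H}
d^c_\pm\omega_\pm=\pm H,\qquad H=-\sum_jdx^j\wedge\eta_j,
\end{equation}
and $H$ is closed because its coefficients are constant. This is (\ref{gk}).
\end{proof}

The two complex structures commute, so this is a structure of the split type studied in \cite{GHR84,AG07}.

\begin{proposition}\label{quotient}
Let $(V,C,W,h)$ be a cone datum and $\Lambda\subset V\oplus W$ a lattice. Let a group $\Delta$ act by automorphisms of the datum which preserve $\Lambda$, and suppose that its action on $C$ is free, properly discontinuous and cocompact. Then
$$M=(\Lambda\rtimes\Delta)\backslash(T\times W)$$
is a compact aspherical \gk\ manifold with fundamental group $\Lambda\rtimes\Delta$. It is a torus bundle over $\Delta\backslash C$ which has a section, and $[H]\neq0$ in $H^3(M;\R)$.
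\end{proposition}

\begin{proof}
Identify $T\times W$ with $C\times(V\oplus W)$ by $(x+iy,w)\mapsto(y,(x,w))$. This space is contractible, and its quotient by $\Lambda$ is $C\times F$, where $F=(V\oplus W)/\Lambda$ is a compact torus. The diagonal action of $\Delta$ on $C\times F$ is free, properly discontinuous and cocompact, because the action on $C$ is. So $M$ is a compact $F$-bundle over $\Delta\backslash C$, and the structure of Proposition \ref{local} descends to it. The group $\Delta$ fixes $0\in F$, which gives the section. By (\ref{H}), $H$ restricts to a nonzero translation invariant form on $F$, so it is not exact.
\end{proof}

\section{Arithmetic quotients}

We now produce data which satisfy the hypotheses of Proposition \ref{quotient}. Compactness will come from the following classical theorem.

\begin{theorem}\label{bhc}
{\em (Borel--Harish-Chandra, Mostow--Tamagawa; see \cite{Bo69})} Let $\bG$ be a connected semisimple algebraic group over $\Q$ and let $\Gamma\subset\bG(\Q)$ be an arithmetic subgroup. Then $\Gamma$ is discrete in $\bG(\R)$ and has torsion free subgroups of finite index. The following conditions are equivalent:
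\begin{enumerate}
\item $\Gamma\backslash\bG(\R)$ is compact;
\item $\bG(\Q)$ has no unipotent element other than the identity;
\item there is no nontrivial homomorphism $\mathbb G_m\to\bG$ defined over $\Q$.
\end{enumerate}
\end{theorem}

Let $\theta=\sqrt[3]{2}\in\R$ and $\zeta=e^{2\pi i/3}$, and consider the following subrings of $\C$:
$$K=\Q(\theta),\qquad E=\Q(\theta,\zeta),\qquad R=\Z[\theta,\zeta]=\Z[\zeta]\oplus\Z[\zeta]\theta\oplus\Z[\zeta]\theta^2.$$
The Galois group of $E$ over $\Q$ is generated by complex conjugation and by the automorphism $\sigma$ of order three with $\sigma\theta=\zeta\theta$ and $\sigma\zeta=\zeta$. Both preserve $R$, and $\overline{\sigma r}=\sigma^2\overline r$ for $r\in E$. The number
$$\eps=1+\theta+\theta^2=(\theta-1)^{-1}>1$$
is a unit of $\Z[\theta]$. Since $|\zeta\theta-1|^2=\theta^2+\theta+1$, we have
\begin{equation}\label{unit}
\eps\,|\sigma\eps|^2=1.
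\end{equation}

Let $W_\Z$ be a nonzero free abelian group of finite rank with an involution. Let $*$ be the antilinear extension of this involution to $W=W_\Z\otimes\C$, and let $V\subset W$ be its fixed space, so that $W=V\otimes_\R\C$. We let $\sigma$ act on $W_\Z\otimes E$ through the coefficients. Then
\begin{equation}\label{star}
(\sigma x)^*=\sigma^2(x^*).
\end{equation}
Define
$$\Lambda=\{(x,\sigma x):x\in W_\Z\otimes R,\ x^*=x\}\subset V\oplus W,$$
and let $u$ act on $V\oplus W$ by $u(y,w)=(\eps y,\sigma(\eps)w)$.

\begin{lemma}\label{inoue}
The group $\Lambda$ is a lattice in $V\oplus W$, and $u\Lambda=\Lambda$.

Suppose further that $(V,C,W,h)$ is a cone datum and that $X\subset C$ is a hypersurface for which $\R_{>0}\times X\to C$, $(r,y)\mapsto ry$, is a diffeomorphism. Let $\Gamma$ act by automorphisms of the datum which preserve $\Lambda$ and $X$, and suppose that its action on $X$ is free, properly discontinuous and cocompact. Then $\Delta=\langle u\rangle\times\Gamma$ satisfies the hypotheses of Proposition \ref{quotient}, and $\Delta\backslash C=S^1\times(\Gamma\backslash X)$.
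\end{lemma}

\begin{proof}
The lattice $W_\Z\otimes\Z[\zeta]$ of $W$ is preserved by $*$, so its intersection $V_\Z$ with $V$ is a lattice in $V$. As $\theta$ is real, the fixed points of $*$ in $W_\Z\otimes R$ are the elements $x_0+\theta x_1+\theta^2x_2$ with $x_j\in V_\Z$, and $\sigma x_j=x_j$. Hence $\Lambda$ is the image of
$$V_\Z\otimes_\Z\Z[\theta]\longrightarrow V\otimes_\R(\R\oplus\C)=V\oplus W,$$
where $\Z[\theta]$ is embedded in $\R\oplus\C$ by $r\mapsto(r,\sigma r)$. The image of $\Z[\theta]$ is a lattice, and therefore so is $\Lambda$. The map $u$ acts on $\Lambda$ as multiplication by the unit $\eps$.

By (\ref{unit}) and the linearity of $h$ in $y$, the map $u$ is an automorphism of the datum. It commutes with all automorphisms, since it acts by scalars on $V$ and $W$. On $C=\R_{>0}\times X$ it multiplies the first coordinate by $\eps$, while $\Gamma$ acts on the second. The remaining claims follow.
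\end{proof}

\subsection{Hermitian matrices}

Let $X_n=\SL_n(\C)/\SU(n)$, realized as the set of positive definite Hermitian matrices of determinant one, with $A\in\SL_n(\C)$ acting by $y\mapsto AyA^*$. The group
$$\Gamma_n=\{\gamma\in\SL_n(R):\gamma^*\gamma=1\}$$
acts on $X_n$ through its Galois conjugate embedding $\gamma\mapsto\sigma\gamma$ into $\SL_n(\C)$.

\begin{theorem}\label{matrices}
For $n\geq2$, the group $\sigma\Gamma_n$ is a cocompact lattice in $\SL_n(\C)$. For every torsion free subgroup $\Gamma\subset\Gamma_n$ of finite index there is a compact aspherical \gk\ manifold $M_\Gamma$ of real dimension $4n^2$, with
$$\pi_1(M_\Gamma)=\Z^{3n^2}\rtimes(\Z\times\Gamma),$$
which is a torus bundle with a section over $S^1\times(\Gamma\backslash X_n)$. In particular, $M_\Gamma$ retracts onto $\Gamma\backslash X_n$.
\end{theorem}

\begin{proof}
The group $\Gamma_n$ is an arithmetic subgroup of the restriction of scalars $\bG$, from $K$ to $\Q$, of the special unitary group of the standard Hermitian form on $E^n$. Thus $\bG(\Q)=\{\gamma\in\SL_n(E):\gamma^*\gamma=1\}$. The embeddings $1,\sigma,\sigma^2$ identify $E\otimes_\Q\R$ with $\C^3$. By (\ref{star}), the conjugate transpose on $M_n(E)\otimes_\Q\R=M_n(\C)^3$ is $(U,A,A')\mapsto(U^*,A'^*,A^*)$. Hence
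$$\bG(\R)=\{(U,A,(A^*)^{-1}):U\in\SU(n),\ A\in\SL_n(\C)\}.$$
The elements of $\bG(\Q)$ are unitary matrices, so only the identity is unipotent. By Theorem \ref{bhc}, $\gamma\mapsto(\gamma,\sigma\gamma)$ embeds $\Gamma_n$ as a cocompact lattice in $\SU(n)\times\SL_n(\C)$. Since $\SU(n)$ is compact, $\sigma\Gamma_n$ is a cocompact lattice in $\SL_n(\C)$. It follows that $\Gamma$ acts freely, properly discontinuously and cocompactly on $X_n$.

Now take $W_\Z=M_n(\Z)$, with transposition as the involution. Then $W=M_n(\C)$ and $V$ is the space of Hermitian matrices. Let $C\subset V$ be the cone of positive definite matrices and let
$$h_y(w,w')=\tr(w'^*\,y\,w).$$
This is a cone datum, and $C=\R_{>0}\times X_n$. The group $\SU(n)\times\SL_n(\C)$ acts on $V\oplus W$ by
\begin{equation}\label{action}
(U,A)\cdot(y,w)=\big(AyA^*,\ (A^*)^{-1}wU^{-1}\big).
\end{equation}
It acts by automorphisms of the datum, because
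$$\tr\big(Uw'^*A^{-1}\cdot AyA^*\cdot(A^*)^{-1}wU^{-1}\big)=\tr(w'^*yw).$$

It remains to see that $\Gamma_n$ preserves $\Lambda$. Let $\gamma\in\Gamma_n$ and $A=\sigma\gamma$. By (\ref{star}), $A^*=\sigma^2(\gamma^*)=(\sigma^2\gamma)^{-1}$. Therefore
$$\sigma A=(A^*)^{-1}\qquad\mbox{and}\qquad\sigma(A^*)=\gamma^{-1}.$$
If $x$ is a Hermitian matrix with entries in $R$, then so is $AxA^*$, and
$$\sigma(AxA^*)=(A^*)^{-1}\,\sigma(x)\,\gamma^{-1}.$$
Comparing with (\ref{action}), we find $(\gamma,A)\cdot(x,\sigma x)=(AxA^*,\sigma(AxA^*))\in\Lambda$. The theorem now follows from Lemma \ref{inoue} and Proposition \ref{quotient}.
\end{proof}

For $n=1$ the same construction gives an Inoue surface with the structure of \cite{AG07}. For $n=2$ the space $X_2$ is hyperbolic 3-space, and $M_\Gamma$ is a $T^{12}$-bundle over the product of a circle and a closed oriented hyperbolic 3-manifold.

\subsection{Octonions}

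Let $W_\Z$ be the span of the standard basis $1,e_1,\dots,e_7$ of the octonions, with octonionic conjugation as the involution. Then $W$ is the algebra of complex octonions. For $w=w_0+\sum w_je_j$ put
$$\tau(w)=w_0,\qquad q(w)=w_0^2+\dots+w_7^2,$$
and define the trilinear form $\beta(x,y,z)=\tau((xy)z)$. We use the following standard facts \cite[Chapters 1 and 3]{SV00}. The form $\beta$ is invariant under cyclic permutations of its arguments, and $\overline{\beta(x,y,z)}=\beta(z^*,y^*,x^*)$. By the principle of triality, the group
\begin{equation}\label{triality}
\{(a,b,c)\in\SO(W,q)^3:\beta(ax,by,cz)=\beta(x,y,z)\mbox{ for all }x,y,z\}
\end{equation}
is isomorphic to $\mathrm{Spin}(8,\C)$, and each of its three projections is a double cover of $\SO(W,q)$. The rational form of this group used below is a well known one, of trialitarian type; see \cite[Chapter 4]{SV00}.

\begin{theorem}\label{octonions}
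There are a closed hyperbolic 7-manifold $N$ and a compact aspherical \gk\ manifold of real dimension 32 which is a torus bundle with a section over $S^1\times N$.
\end{theorem}

\begin{proof}
The space $V$ consists of the elements $y=y_0+iv$, with $y_0\in\R$ and $v$ a real imaginary octonion. On it $q(y)=y_0^2-|v|^2$. Let $C=\{y_0>|v|\}$, and let $X\subset C$ be the hyperboloid $q=1$, which is hyperbolic 7-space. Put
$$h_y(w,w')=\beta(y,w,w'^*).$$
The symmetries of $\beta$ show that $h_y$ is Hermitian. We have $h_1(w,w)=\sum|w_j|^2$ and $h_y(w,w')=h_1(yw,w')$. By alternativity, left multiplication by $iv$ has square $|v|^2$, so the eigenvalues of $h_y$ relative to $h_1$ lie in $\{y_0\pm|v|\}$. Hence $(V,C,W,h)$ is a cone datum.

Identify $\Lambda_\Q=\Lambda\otimes\Q$ with $\{x\in W_\Z\otimes E:x^*=x\}$. This is an 8-dimensional vector space over $K$, on which $q$ is a nondegenerate $K$-valued quadratic form. The decompositions $K\otimes\R=\R\oplus\C$ and $K\otimes\C=\C^3$ induce
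$$\Lambda_\Q\otimes\R=V\oplus W\qquad\mbox{and}\qquad\Lambda_\Q\otimes\C=W^3,$$
the latter by $x\mapsto(x,\sigma x,\sigma^2x)$. Consider the cubic form
$$\kappa(x)=\beta(x,\sigma x,\sigma^2x),\qquad x\in\Lambda_\Q.$$
Its values lie in $E$, and they are fixed by $\sigma$ because $\beta$ is cyclic and has integer coefficients. They are real, because $\kappa(x)=h_x(\sigma x,\sigma x)$ by (\ref{star}). Therefore $\kappa$ takes rational values. Its extension to $V\oplus W$ is $h_y(w,w)$, and its extension to $W^3$ is $\beta$.

Let $\bG$ be the stabilizer of $\kappa$ in the restriction of scalars of $\SO(\Lambda_\Q,q)$ from $K$ to $\Q$. It is an algebraic group over $\Q$, and $\bG(\C)$ is the group (\ref{triality}), so $\bG$ is connected and semisimple. Its real points are the pairs $(a,b)\in\SO(V,q)\times\SO(W,q)$ which preserve $h$. The projection $(a,b)\mapsto a$ comes from an isogeny defined over $\R$. So the identity component $\bG(\R)^0$ is a finite cover of $\SO(V,q)^0$, the group of orientation preserving isometries of $X$. In particular $\bG(\R)^0$ acts by automorphisms of the cone datum.

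We claim that there is no nontrivial $\mu:\mathbb G_m\to\bG$ defined over $\Q$. Suppose there is one. Its weight spaces in $\Lambda_\Q$ are $K$-subspaces, so after tensoring with $\R$ each nonzero one has a nonzero component in both $V$ and $W$. Thus $V$ and $W$ have the same set of weights. Let $m\neq0$ be a weight of largest absolute value, and let $w\in W$ be a nonzero vector of weight $m$. The linear function $y\mapsto h_y(w,w)$ is positive on $C$, so it is nonzero on some weight vector $y\in V$, say of weight $k$. Invariance of $h$ gives
$$h_y(w,w)=s^{k+2m}h_y(w,w)\qquad\mbox{for all }s>0.$$
So $k=-2m$, which contradicts the choice of $m$ and proves the claim.

By Theorem \ref{bhc}, the stabilizer of $\Lambda$ in $\bG(\R)^0$ is a cocompact lattice. A torsion free subgroup $\Gamma$ of finite index acts freely, properly discontinuously and cocompactly on $X$. Lemma \ref{inoue} and Proposition \ref{quotient} give the result, with $N=\Gamma\backslash X$.
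\end{proof}

\section{Fundamental groups}

Theorem \ref{matrices} applies to all torsion free subgroups of finite index in $\Gamma_2$, and not only to congruence subgroups. We exploit this freedom by means of the next two results. The first refines an earlier theorem of Sun \cite{Su15}. The second had been announced by Aitchison, and the construction behind it was used in \cite{KM17} to obtain universality for representations of 3-manifold groups.

\begin{theorem}\label{liusun}
{\em (Liu--Sun \cite[Theorem 1.1]{LS18})} Let $N_0$ be a closed oriented hyperbolic 3-manifold and let $N$ be any closed oriented 3-manifold. Then some finite cover of $N_0$ admits a map of degree one to $N$.
\end{theorem}

\begin{theorem}\label{panovpetrunin}
{\em (Panov--Petrunin \cite{PP12})} Every finitely presented group is the fundamental group of the quotient of a closed oriented 3-manifold by a piecewise linear involution with only isolated fixed points.
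\end{theorem}

\begin{theorem}\label{three manifolds}
For every closed connected oriented 3-manifold $N$ there are a compact aspherical \gk\ manifold $M$ of real dimension 16 and a dominant map $M\to N$ which is surjective on integral homology.
\end{theorem}

\begin{proof}
Choose a torsion free subgroup $\Gamma'\subset\Gamma_2$ of finite index, and apply Theorem \ref{liusun} to $N_0=\Gamma'\backslash X_2$. We obtain a subgroup $\Gamma\subset\Gamma'$ of finite index and a map $\Gamma\backslash X_2\to N$ of degree one. By Theorem \ref{matrices} there is a map $M_\Gamma\to\Gamma\backslash X_2$ with a section. Both maps are surjective on integral homology, and both are dominant by Lemma \ref{dominant}. So their composite has the required properties.
\end{proof}

Every integral homology class of degree three is represented by a closed oriented 3-manifold. So every such class, in any connected space, is the image of a class on a compact \gk\ manifold. By (K3), the corresponding statement for K\"ahler manifolds is false even rationally.

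\begin{theorem}\label{groups}
For every finitely presented group $G$ there are a compact aspherical \gk\ manifold $M$ of real dimension 16 and a surjection $\pi_1(M)\to G$ such that
$$H^2(G;\V)\longrightarrow H^2(\pi_1(M);\V)=H^2(M;\V)$$
is injective for every $\Q G$-module $\V$.
\end{theorem}

\begin{proof}
By Theorem \ref{panovpetrunin} there are a closed oriented 3-manifold $N$ and an involution of $N$ whose quotient $P$ is connected and has fundamental group $G\times\Z^4$. No 3-manifold group contains $\Z^4$ \cite[Chapter 9]{He76}, so the involution is not free. It therefore has a fixed point, and in particular $N$ is connected. Let $M\to N$ be given by Theorem \ref{three manifolds}. By Lemma \ref{dominant}, the composite $M\to N\to P$ is dominant and $\pi_1(M)\to G\times\Z^4$ is 2-dominant. The projection $G\times\Z^4\to G$ has a section, so it is 2-dominant too. Hence so is $\pi_1(M)\to G$.
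\end{proof}

We conclude with the restrictions listed in the introduction.

\begin{corollary}
Each of {\em (K1)--(K4)} fails for a compact aspherical \gk\ manifold of real dimension 16. More precisely:
\begin{enumerate}
\item Every nonzero triple Massey product of degree one classes of a finitely presented group pulls back to a nonzero product on such a manifold. In particular, there is such a manifold whose fundamental group is not that of any formal space.
\item Every finitely generated $\Q[t^{\pm1}]$-module is a direct summand of the first homology of an infinite cyclic cover of such a manifold. In particular, Jordan blocks of every size occur.
\item There is such a manifold which retracts onto a closed hyperbolic 3-manifold.
\item For every $n\geq2$ and every $\Gamma$ as in Theorem \ref{matrices}, the representation $\pi_1(M_\Gamma)\to\sigma\Gamma\subset\SL_n(\C)$ is irreducible and locally rigid, and preserves no nonzero Hermitian form.
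\end{enumerate}
\end{corollary}

\begin{proof}
The first claim follows from Theorem \ref{groups}, Lemma \ref{inherit} and Example \ref{heisenberg}. Here we use that Massey products vanish on formal spaces, and that the vanishing of a product of degree one classes depends only on the fundamental group. The second claim follows from Theorem \ref{groups}, Lemma \ref{inherit} and Example \ref{modules}. The third is the case $n=2$ of Theorem \ref{matrices}.

For the fourth, Borel's density theorem \cite{Ra72} says that $\sigma\Gamma$ is Zariski dense in $\SL_n(\C)$, regarded as a real algebraic group. So the representation is irreducible and preserves no nonzero Hermitian form, and $H^0(\Gamma;\mathfrak g)=0$ for $\mathfrak g=\mathfrak{sl}_n(\C)$. By Weil's rigidity theorem for cocompact lattices \cite{Ra72}, $H^1(\Gamma;\mathfrak g)=0$. With $\Delta=\langle u\rangle\times\Gamma$ there is an exact sequence
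$$0\to H^1(\Delta;\mathfrak g)\to H^1(\pi_1(M_\Gamma);\mathfrak g)\to\Hom(\Lambda,\mathfrak g)^\Delta.$$
Since $u$ acts trivially on $\mathfrak g$, the first group is $H^1(\Gamma;\mathfrak g)\oplus H^0(\Gamma;\mathfrak g)=0$. The last group vanishes as well, because $u-1$ acts on $\Lambda\otimes\Q$ as multiplication by $\eps-1$, which is invertible. Thus $H^1(\pi_1(M_\Gamma);\mathfrak g)=0$, and this implies local rigidity.
\end{proof}

Taking products with flat complex tori, one obtains Theorems \ref{three manifolds} and \ref{groups} in every even dimension at least 16.

\begin{thebibliography}{99}

\bibitem{ABCKT} J. Amor\'os, M. Burger, K. Corlette, D. Kotschick and D. Toledo, {\it Fundamental groups of compact K\"ahler manifolds}, Math. Surveys Monogr. 44, Amer. Math. Soc., 1996.

\bibitem{AG07} V. Apostolov and M. Gualtieri, Generalized K\"ahler manifolds, commuting complex structures, and split tangent bundles, {\it Comm. Math. Phys.} 271 (2007), 561--575.

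\bibitem{Bo69} A. Borel, {\it Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem{BF23} B. Brienza and A. Fino, Generalized K\"ahler manifolds via mapping tori, arXiv:2305.11075.

\bibitem{BLW18} N. Budur, Y. Liu and B. Wang, The monodromy theorem for compact K\"ahler manifolds and smooth quasi-projective varieties, {\it Math. Ann.} 371 (2018), 1069--1086.

\bibitem{CT89} J. Carlson and D. Toledo, Harmonic mappings of K\"ahler manifolds to locally symmetric spaces, {\it Publ. Math. IH\'ES} 69 (1989), 173--201.

\bibitem{Ca07} G. R. Cavalcanti, Formality in generalized K\"ahler geometry, {\it Topology Appl.} 154 (2007), 1119--1125; arXiv:math/0603596.

\bibitem{DGMS75} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, Real homotopy theory of K\"ahler manifolds, {\it Invent. Math.} 29 (1975), 245--274.

\bibitem{Dw75} W. Dwyer, Homology, Massey products and maps between groups, {\it J. Pure Appl. Algebra} 6 (1975), 177--190.

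\bibitem{EP19} H. Endo and A. Pajitnov, On generalized Inoue manifolds, arXiv:1903.08030.

\bibitem{FP21} A. Fino and F. Paradiso, Generalized K\"ahler almost abelian Lie groups, arXiv:2008.00458.

\bibitem{FT09} A. Fino and A. Tomassini, Non-K\"ahler solvmanifolds with generalized K\"ahler structure, {\it J. Symplectic Geom.} 7 (2009), 1--14.

\bibitem{GHR84} S. J. Gates, C. Hull and M. Ro\v cek, Twisted multiplets and new supersymmetric nonlinear $\sigma$-models, {\it Nuclear Phys. B} 248 (1984), 157--186.

\bibitem{Gu04} M. Gualtieri, Generalized geometry and the Hodge decomposition, arXiv:math/0409093.

\bibitem{Gu14} M. Gualtieri, Generalized K\"ahler geometry, {\it Comm. Math. Phys.} 331 (2014), 297--331.

\bibitem{He76} J. Hempel, {\it 3-manifolds}, Ann. of Math. Studies 86, Princeton Univ. Press, 1976.

\bibitem{In74} M. Inoue, On surfaces of class VII$_0$, {\it Invent. Math.} 24 (1974), 269--310.

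\bibitem{JY93} J. Jost and S.-T. Yau, A nonlinear elliptic system for maps from Hermitian to Riemannian manifolds and rigidity theorems in Hermitian geometry, {\it Acta Math.} 170 (1993), 221--254.

\bibitem{KM17} M. Kapovich and J. Millson, On representation varieties of 3-manifold groups, {\it Geom. Topol.} 21 (2017), 1931--1968.

\bibitem{LS18} Y. Liu and H. Sun, Virtual 1-domination of 3-manifolds, {\it Compos. Math.} 154 (2018), 621--639.

\bibitem{MSZ23} A. Milivojevi\'c, J. Stelzig and L. Zoller, Formality is preserved under domination, arXiv:2306.12364.

\bibitem{OT05} K. Oeljeklaus and M. Toma, Non-K\"ahler compact complex manifolds associated to number fields, {\it Ann. Inst. Fourier} 55 (2005), 161--171.

\bibitem{PP12} D. Panov and A. Petrunin, Telescopic actions, {\it Geom. Funct. Anal.} 22 (2012), 1814--1831.

\bibitem{Ra72} M. S. Raghunathan, {\it Discrete subgroups of Lie groups}, Springer, 1972.

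\bibitem{Sa86} J. H. Sampson, Applications of harmonic maps to K\"ahler geometry, {\it Contemp. Math.} 49 (1986), 125--134.

\bibitem{Si92} C. Simpson, Higgs bundles and local systems, {\it Publ. Math. IH\'ES} 75 (1992), 5--95.

\bibitem{SV00} T. A. Springer and F. D. Veldkamp, {\it Octonions, Jordan algebras and exceptional groups}, Springer, 2000.

\bibitem{SW25} J. Streets and X. Wang, Pluriclosed flow on Oeljeklaus--Toma manifolds, arXiv:2512.11246.

\bibitem{Su15} H. Sun, Virtual domination of 3-manifolds, {\it Geom. Topol.} 19 (2015), 2277--2328.

\bibitem{Vi63} \`E. B. Vinberg, The theory of convex homogeneous cones, {\it Trudy Moskov. Mat. Obshch.} 12 (1963), 303--358.

\end{thebibliography}

\end{document}
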